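# The critical window of Gaussian free field percolation on expanders and high-dimensional tori

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the level sets of the zero-average Gaussian free field on the metric graph of a large finite graph. We assume only that the degrees are bounded and that the heat kernel decays as in some dimension larger than six. This covers all bounded-degree expanders and the tori of every dimension $d\ge7$. We show that, throughout the critical window, the rescaled cluster volumes converge to Aldous's limit for the Erdős–Rényi graph, and that the clusters above and below the level become independent. In addition, the volume, the field mass and the capacity of a large cluster are asymptotically proportional.

## 1 Introduction

*Level-set percolation of the Gaussian free field* is a model of bond percolation with long-range dependence. Each vertex of a graph receives a Gaussian height, with covariance given by the Green function. The heights are interpolated along the edges by Brownian bridges, and one keeps the part of the graph that lies above a given level. This metric-graph version of the model is due to Lupu (2016). On $\mathbb Z^d$, $d\geq3$, its critical level is $0$.

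The critical behavior on $\mathbb Z^d$ depends on the position of $d$ relative to $6$. Following Ding and Wirth (2020) and Drewitz, Prévost and Rodriguez (2023), the order of the one-arm probability was found by Cai and Ding (2023, 2024) for $d\ne6$ and by Gao (2026) for $d=6$. Rodriguez, Shi and Zhang (2026) treat general high-dimensional infinite graphs. Below dimension six, see Drewitz, Prévost and Rodriguez (2024) for cluster volumes and Cai and Ding (2026) for the scaling limit.

On a finite graph with $n$ vertices, the benchmark for mean-field behavior is the Erdős–Rényi graph. Its critical window has width $n^{-1/3}$, its largest components have size of order $n^{2/3}$, and Aldous (1997) identified their limit law. For Bernoulli percolation on tori of sufficiently high dimension, the order $n^{2/3}$ is due to Borgs et al. (2005) and Heydenreich and van der Hofstad (2011). The limit law came much later: see Blanc-Renaudie, Broutin and Nachmias (2024) for the hypercube and Blanc-Renaudie and Nachmias (2025) for the torus. On expanders, Nachmias (2009) obtains the order $n^{2/3}$ under transitivity and a girth condition.

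On a finite graph the free field is normalized to have zero average. The off-critical level sets of its discrete version were studied by Abächerli (2019), Abächerli and Černý (2020) and Conchon-Kerjan (2023). The closest work to ours is that of Goswami and Pal (2026). They show that on the metric graph of a bounded-degree expander the window has width of order $n^{-1/3}$ and the largest cluster has volume of order $n^{2/3}$. To our knowledge the limit law was open, and on tori so was the order of magnitude.

This article identifies the limit law under a single heat kernel bound (Theorem 1), which holds on expanders and on tori of dimension at least $7$ (Corollary 2). We also prove a law of large numbers inside large clusters (Theorem 3). The strategy has parallels with the treatment of critical branching random walks by Lehéricy (2025), as explained in Section 2.4.

Section 3 constructs a martingale and derives a priori estimates. Section 4 proves the law of large numbers, and Section 5 proves the theorems. Two technical proofs are left to the Appendix.

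## 2 Main results

### 2.1 Preliminaries

**Graphs.** Let $G=(V,E)$ be a connected simple graph with $n$ vertices. Set
$$\mathcal Lf(x)=\sum_{y\sim x}(f(x)-f(y)),\qquad p_t=e^{-t\mathcal L},\qquad g(x,y)=\int_0^\infty\Big(p_t(x,y)-\frac1n\Big)dt .$$
The metric graph $\tilde G$ is obtained by replacing each edge by a unit segment. For a function $f$ on $\tilde G$, write $\mathcal E(f)=\int_{\tilde G}|f'|^2$ and $\bar f=\frac1n\sum_{x\in V}f(x)$.

**The field.** Under $\mathbb P^a$, the vector $(\psi_x)_{x\in V}$ is Gaussian with mean $a$ and covariance $g$, so that $\bar\psi=a$. It is extended to $\tilde G$ by independent standard Brownian bridges, and we still write $g$ for its covariance on $\tilde G$. Thus $\{\psi>0\}$ is the set where the zero-average field exceeds $-a$.

**Clusters.** A *cluster* $\mathcal C$ is the closure of a connected component of $\{\psi\ne0\}$ that contains a vertex. We write $\sigma(\mathcal C)$ for its sign, $|\mathcal C|$ for its number of vertices, and $m(\mathcal C)=\sum_{x\in\mathcal C\cap V}|\psi_x|$ for its *mass*. Volume and mass extend additively to unions of clusters. Let $(\mathcal C_i^+)_{i\ge1}$ and $(\mathcal C_i^-)_{i\geq1}$ be the positive and negative clusters in decreasing order of volume, completed by empty sets.

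**Capacity.** All closed subsets of $\tilde G$ below have finitely many components. For such a set $K$, let
$$\kappa(K)=\inf\{\mathcal E(f): f|_K=0,\ \bar f=1\}.$$
We have $\kappa(\emptyset)=0$, and $\kappa(K)<\infty$ unless $V\subset K$.

**Aldous's limit.** Let $W$ be a standard Brownian motion. Let $\mathcal X^\alpha$ be the decreasing sequence of the lengths of the excursions of $W_t+\alpha t-t^2/2$ above its running minimum. It belongs to $\ell^2$ and all its terms are positive (Aldous, 1997). With $\mathbf e$ the normalized Brownian excursion, put
$$\varpi(x)=\frac{\mathbb E\exp\big(x^{3/2}\int_0^1\mathbf e\big)}{\sqrt{2\pi}\,x^{5/2}},\qquad \Gamma_\alpha(x)=\frac12\int_0^x(u-\alpha)^2du .$$
By Janson and Spencer (2007, Theorem 4.1 and Section 8), the $k$-th factorial moment measure of $\mathcal X^\alpha$, seen as a point process on $(0,\infty)$, has density
$$e^{-\Gamma_\alpha(x_1+\dots+x_k)}\prod_{i=1}^k\varpi(x_i).\tag{1}$$

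### 2.2 Statement of the theorems

We consider a sequence of graphs with $n\to\infty$.

**Assumptions 1.** There are constants $\Delta$, $C_0$ and $d>6$ such that, for every graph of the sequence,

1. all degrees are at most $\Delta$;
2. $p_t(x,x)\le\frac1n+C_0t^{-d/2}$ for all $x\in V$ and $t>0$.

Let $\lambda_n$ be a median under $\mathbb P^0$ of $\kappa(\mathcal C)/m(\mathcal C)$, where $\mathcal C$ is a cluster of maximal volume. Define
$$\theta_n=\frac1n\sum_{x\in V}\sqrt{\frac2{\pi g(x,x)}},\qquad \omega_n=\Big(\frac2{\lambda_nn}\Big)^{1/3},\qquad v_n=\frac{n\omega_n}2 .$$

**Theorem 1.** *Under Assumptions 1, $\lambda_n$ and $\theta_n$ are bounded away from $0$ and $\infty$. If $a_n/\omega_n\to\alpha\in\mathbb R$, then under $\mathbb P^{a_n}$*
$$\frac1{\theta_nv_n}\Big((|\mathcal C_i^+|)_{i\ge1},\,(|\mathcal C_i^-|)_{i\ge1}\Big)\longrightarrow\big(\mathcal X^{\alpha},\tilde{\mathcal X}^{-\alpha}\big)$$
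*in distribution in $\ell^2\times\ell^2$, where $\tilde{\mathcal X}^{-\alpha}$ is a copy of $\mathcal X^{-\alpha}$ independent of $\mathcal X^\alpha$.*

**Corollary 2.** *Theorem 1 applies to every sequence of graphs with bounded degrees and spectral gap bounded away from $0$. It also applies to the tori $(\mathbb Z/M\mathbb Z)^d$ for every $d\ge7$, and in that case $\lambda_n$ and $\theta_n$ converge as $M\to\infty$.*

The next result says that the three ways of measuring a large cluster agree.

**Theorem 3.** *In the setting of Theorem 1, for every fixed $i$, in probability,*
$$\frac{|\mathcal C_i^\pm|}{\theta_n\,m(\mathcal C_i^\pm)}\to1,\qquad\frac{\kappa(\mathcal C_i^\pm)}{\lambda_n\,m(\mathcal C_i^\pm)}\to1 .$$

### 2.3 On our hypotheses

We require no transitivity, no lower bound on the girth and no local limit. This is why $\lambda_n$ and $\theta_n$ are allowed to depend on $n$.

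The bound $d>6$ is the natural one. In a box of side $M$ of $\mathbb Z^d$ with $3\le d\le5$, the largest critical cluster has volume of order $M^{(d+2)/2}$, which is much larger than $(M^d)^{2/3}$ (Drewitz, Prévost and Rodriguez, 2024). For $d=6$ one expects logarithmic corrections in view of Gao (2026). We do not treat these dimensions.

### 2.4 Connection with branching random walks

Building on Lalley and Shao (2015), Lehéricy (2025) handles arbitrary dependence between siblings by passing to Palm measures. This produces a martingale up to a remainder. The remainder is controlled in expectation, and optional stopping leads to a Brownian Feynman–Kac formula on a scale set by the unknown quantity itself. Volumes are then reached by recognizing an exponential weight as a change of measure to an almost-critical model.

Our proof resembles this scheme, though it uses none of the theorems of that article. Here the Palm measures are those of the point process of clusters, and the exponential weight is a change of level. Optional stopping compares the end of the exploration of a cluster with the hitting time of a parabola. The remainder measures how far capacity is from being proportional to mass.

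The exploration martingale goes back to Lupu and Werner (2018) and Ding and Wirth (2020). The link between a change of level and capacity is from Drewitz, Prévost and Rodriguez (2023), and a zero-average capacity is the main tool of Goswami and Pal (2026). The main new ingredient is the control of the remainder in Section 4, obtained by reversing the sign of one cluster.

## 3 The martingale and a priori estimates

From now on Assumptions 1 hold and $n$ is large. We write
$$N=n^{2/3},\qquad\beta=2/d<1/3,$$
and fix $\eta\in(0,1]$ with $\eta<d/2-3$. Constants $c,C$ may depend on $\Delta,C_0,d$. Further dependence is shown by subscripts or stated.

### 3.1 Potential theory

For $s\in(0,1]$ let $R_s=\int_0^\infty(1-e^{-st})(p_t-\frac1n)dt$. As quadratic forms, $0\le R_s\le g$. The next two lemmas are proved in the Appendix. Products of kernels are matrix products on $V$.

**Lemma 4.** *The spectral gap of $\mathcal L$ is at least $cn^{-\beta}$. For $x,y\in V$ and $U\subset V$:*

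1. *$g(x,y)$ and $R_s(x,y)$ are at least $-Cn^{\beta-1}$;*
2. *$\sum_{y\in V}|g(x,y)|\le Cn^\beta$ and $\sum_{y\in U}g(x,y)\le C|U|^\beta$;*
3. *$g^3(x,x)\le C$ and $(gR_sg)(x,x)\le Cs^\eta$;*
4. *if $|U|\le n/2$, all eigenvalues of $(g(x,y))_{x,y\in U}$ are at least $1/(4\Delta)$.*

In particular $c\le g(x,x)\le C$, so $c\le\theta_n\le C$.

**Lemma 5.** *For every $\varepsilon\in(0,\frac14]$ there is $\delta>0$ such that, for every $a$, the following event $\Omega_\varepsilon$ has $\mathbb P^a$-probability at least $1-n^{-10}$: every cluster with $|\mathcal C|\ge\log n$ has at most $\varepsilon|\mathcal C|$ vertices at which $|\psi|<\delta$.*

On $\Omega_{1/4}$, every cluster satisfies $|\mathcal C|\le\max(Cm(\mathcal C),\log n)$.

If $\kappa(K)<\infty$, let $w_K\ge0$ be the minimizer in the definition of $\kappa(K)$. It is linear on each segment of $\tilde G\setminus(K\cup V)$ and positive on $V\setminus K$, and $w_\emptyset=1$. For $K\neq\emptyset$, let $H_Kf$ be the harmonic extension of $f|_K$. The Euler–Lagrange equation, applied to $f-H_Kf$, gives
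$$\mathcal E(w_K,f)=\kappa(K)\big(\bar f-\overline{H_Kf}\big).\tag{2}$$
We also use the reproducing property $\mathcal E(f,g(x,\cdot))=f(x)-\bar f$. For $U\subset V$, let $U^+$ be the set of vertices within distance $1$ of $U$, and write $\mathcal C^+=(\mathcal C\cap V)^+$.

**Lemma 6.**

1. *For every finite nonzero measure $e$ on $K$, we have $\kappa(K)\ge e(K)^2/\langle e,ge\rangle\ge2e(K)-\langle e,ge\rangle$.*
2. *Fix $L$. Suppose that $\kappa(K)\le LN$, that $|U|\le LN$, and that $A$ is contained in the union of the edges with an endpoint in $U$. Then, for $n$ large, $\kappa(K\cup A)\le\kappa(K)+C|U|$.*

*Proof.* We have $e(K)=\int(1-w_K)\,de=-\mathcal E(w_K,ge)$, so point 1 is the Cauchy–Schwarz inequality.

For point 2, take $f=g(x,\cdot)$ in (2), with $x\in V$. Lemma 4 and the maximum principle give $w_K(x)\le1+C\kappa(K)n^{\beta-1}\le2$. Hence $w_K$ has total variation at most $4$ on each edge.

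Let $\chi$ be linear on edges, equal to $1$ on $U^+$ and to $0$ at the other vertices. The function $f=w_K(1-\chi)$ vanishes on $K\cup A$. It differs from $w_K$ on at most $\Delta|U^+|$ edges, and on these $|f'|\le|w_K'|+2$. Therefore $\mathcal E(f)\le\kappa(K)+20\Delta|U^+|$, while $\bar f\ge1-2|U^+|/n$. Use $f/\bar f$ as a test function. ∎

### 3.2 Change of measure and the martingale

Suppose $\kappa(K)<\infty$. Let $\mathbb P^0_K$ be the law of the centered Gaussian field with Cameron–Martin space $\mathcal H_K=\{f:f|_K=0,\ \bar f=0\}$ and squared norm $\mathcal E$. Let $\mathbb P_K^b$ be the law of this field plus $bw_K$. Thus $\mathbb P^b_\emptyset=\mathbb P^b$.

By (2), $w_K$ is orthogonal to $\mathcal H_K$. So if $K\ne\emptyset$ and $b$ is random with law $\mathcal N(0,1/\kappa(K))$, we obtain the usual free field with zero boundary condition on $K$. We denote its law by $\mathbb P_K$.

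For a cluster $\mathcal C$ of a field that vanishes on $K$, set
$$\tau(\mathcal C)=\kappa(K\cup\mathcal C)-\kappa(K),\qquad B(\mathcal C)=\kappa(K\cup\mathcal C)\,\sigma(\mathcal C)\,m(\mathcal C)/n .\tag{3}$$
We often omit the argument $\mathcal C$.

**Proposition 7.** *Fix $L$. Let $\kappa(K)\le LN$, let $o\in V\setminus K$, and let $\mathcal C$ be the cluster of $o$.*

1. *We have $\tau<\infty$ almost surely under $\mathbb P^0_K$. On $\{\tau<\infty\}$, the law of $\psi\mathbf 1_{\mathcal C}$ under $\mathbb P_K^b$ has density $e^{bB-b^2\tau/2}$ with respect to its law under $\mathbb P^0_K$. On this event, given $\psi\mathbf 1_{\mathcal C}$, the field $\psi\mathbf 1_{\mathcal C^c}$ has law $\mathbb P_{K\cup\mathcal C}^{\,b-\sigma m/n}$.*
2. *There are a deterministic $t_o\in(0,C]$ and, under $\mathbb P^b_K$, a Brownian motion $(B_t)_{t\ge t_o}$ with drift $b$, with the following properties. The time $\tau$ is a stopping time, the process has no zero before $\tau$, and $B_\tau=B(\mathcal C)$ if $\tau<\infty$. The value $B_{t_o}$ is a deterministic positive multiple of $\psi_o$, with $\mathbb E_K^0[B_{t_o}^2]=t_o$ and $\mathbb E^0_K[\psi_oB_{t_o}]=w_K(o)$.*

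*Proof.* First let $A\ni o$ be deterministic, and suppose that $K'=K\cup A$ has finite capacity. Write $H=H_{K'}\psi$. The orthogonal projection of $\psi$ on $\mathcal H_{K'}$ is $\psi-H-(b-\bar H)w_{K'}$. It has law $\mathbb P^0_{K'}$ and is independent of $\psi|_A$.

On $A$, the function $w_K$ coincides with $w_K-w_{K'}\in\mathcal H_K$. By (2), the latter has energy $t(A)=\kappa(K')-\kappa(K)$, and under $\mathbb P_K^0$ its pairing with $\psi$ is $B(A)=\kappa(K')\bar H$. This is a function of $\psi|_A$. By the Cameron–Martin formula, $e^{bB(A)-b^2t(A)/2}$ is the density of $\mathbb P^b_K$ with respect to $\mathbb P^0_K$ on the $\sigma$-field generated by $\psi|_A$.

Both statements extend to random compact connected sets $A\ni o$ that are optional, meaning that $\{A\subset O\}$ is determined by $\psi|_O$ for every open $O$. As for the strong Markov property of Lupu (2016), replace $A$ by the union of the closed dyadic segments of length $2^{-j}$ that meet it, and let $j\to\infty$ on $\{t(A)<\infty\}$.

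For $A=\mathcal C$ we have $H=\psi\mathbf 1_{\mathcal C}$, so $t(A)$ and $B(A)$ are given by (3). Under $\mathbb P^0_K$ the field has zero sum, so some vertex lies outside $K\cup\mathcal C$. This proves point 1.

Let $A_u$ be the closed ball of radius $u$ around $o$ for the intrinsic distance of $\mathcal C$. It is optional, and $t(A_u)$ and $B(A_u)$ are continuous in $u$ as long as $t(A_u)<\infty$. Stopped when $t(A_u)$ reaches any fixed value, $e^{bB(A_u)-b^2t(A_u)/2}$ is a density process, hence a $\mathbb P^0_K$-martingale, for every $b$. So $B(A_u)$ is a continuous local martingale with bracket $t(A_u)-t(A_0)$.

The theorems of Girsanov and Dubins–Schwarz, on an enlarged space, now give the Brownian motion, with $t_o=t(\{o\})$. Lemma 6 gives $t_o\le C$. By the maximum principle, $\sigma\bar H\ge|\psi_o|/n>0$ throughout the exploration. Finally, $\mathbb E^0_K[\psi_oB_{t_o}]=\frac d{db}\mathbb E^b_K[\psi_o]=w_K(o)$. ∎

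Since $\sum_ow_K(o)=n$, the measure $\hat{\mathbb P}_K(o,d\psi)=\frac1n\psi_oB_{t_o}\mathbb P_K^0(d\psi)$ is a probability. Under it, $(B_t)$ is still a Brownian motion, and $\hat{\mathbb E}_K|B_{t_o}|\le C$. For $\Phi\ge0$,
$$\mathbb E^0_K\sum_{\mathcal C}m(\mathcal C)\Phi(\mathcal C)=n\,\hat{\mathbb E}_K\big[\Phi(\text{cluster of }o)/|B_{t_o}|\big].\tag{4}$$
Optional stopping for the nonnegative supermartingale $|B_{t\wedge\tau}|$ yields
$$\mathbb E^0_K\sum_{\mathcal C}m^2\,\kappa(K\cup\mathcal C)\le n^2 .\tag{5}$$

A Brownian motion started at $y$ avoids $0$ for a time $t$ with probability at most $|y|/\sqrt t$. Also $\mathbb E_K^0\sum_{\mathcal C} m\le Cn$, since $\mathbb E_K^0\psi_x^2\le g(x,x)$. Hence, for all $t>0$,
$$\mathbb E^0_K\sum_{\mathcal C}m\,\mathbf 1_{\tau>t}\le\frac{Cn}{\sqrt t},\qquad\mathbb E^0_K\sum_{\mathcal C}m\,(\tau\wedge t)\le Cn\sqrt t .\tag{6}$$

### 3.3 Palm measures

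Let $\nu_k^a$ be the intensity under $\mathbb P^a$ of ordered $k$-tuples of distinct clusters, each carrying the restriction of $\psi$. We write $K$ both for a tuple and for its union. The measure $\nu_0^a$ is the unit mass at $K=\emptyset$. Iterating Proposition 7 gives, for $\Phi\ge0$ supported on $\{\kappa(K\cup\mathcal C)\le LN\}$,
$$\nu^a_{k+1}(\Phi)=\int\nu_k^a(dK)\ \mathbb E_K^0\sum_{\mathcal C}\Phi(K,\mathcal C)\,e^{bB-b^2\tau/2},\qquad b=a-\frac1n\sum_{x\in K\cap V}\psi_x .\tag{7}$$
Since $n=N^{3/2}$, the exponent in (7) is $O(1)$ whenever $a=O(N^{-1/2})$ and $K\cup\mathcal C$ has mass and capacity $O(N)$.

For $L\ge1$, let $\mathcal R_L$ be the set of *$L$-regular* clusters, defined by
$$N/L\le m(\mathcal C)\le LN,\qquad\kappa(\mathcal C)\ge N/L,\qquad|\mathcal C|\le LN .$$
By Lemma 6, they also satisfy $\kappa(\mathcal C)\le CLN$ and $|\mathcal C|\ge cN/L$.

**Lemma 8.** *Let $|a|\le AN^{-1/2}$. The constants below depend on $k,L,L',A$.*

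1. *On $\mathcal R_L^k$ we have $c\nu_k^0\le\nu_k^a\le C\nu_k^0$, and $\nu^a_k(\mathcal R_L^k)\le C$. In particular, the number $\#\mathcal R_L$ of regular clusters has bounded moments of every order.*
2. *If $\Phi(\mathcal C)\ge0$ vanishes unless $m(\mathcal C)\le L'N$ and $\kappa(\mathcal C)\le L'N$, then $\nu_{k+1}^a(\mathbf 1_{\mathcal R_L^k}\otimes\Phi)\le C\nu_1^0(\Phi)$.*

*Proof.* Add the regular clusters one at a time using (7). Each adds $O(N)$ to the mass and, by Lemma 6, to the capacity. So all exponents are bounded. At each step, (5) gives $\mathbb E^0_K[\#\mathcal R_L]\le L^3$. For point 2, use the symmetry of $\nu_{k+1}^a$ to begin with the cluster on which $\Phi$ is evaluated. ∎

### 3.4 Control of the irregular clusters

We must rule out clusters of large mass and small capacity. Let $\mu_{\mathcal C}=|\psi|\mathbf 1_{\mathcal C\cap V}$, and set $\chi_n=\mathbb E^0\sum_{\mathcal C}m(\mathcal C)|\mathcal C|$, which is finite.

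**Lemma 9.** *Let $R$ be a symmetric matrix with $0\le R\le g$. There are random variables $Q_R(\mathcal C)\ge0$ such that, under $\mathbb P^0$,*
$$\langle\mu_{\mathcal C},R\mu_{\mathcal C}\rangle\le2Q_R(\mathcal C)+Cn^{2\beta-2}m^2\kappa(\mathcal C),\qquad \mathbb E^0\sum_{\mathcal C}m\,Q_R\le C\chi_n\max_x(gRg)(x,x).$$

*Proof.* By Proposition 7, the conditional mean of $\psi$ given $\psi\mathbf 1_{\mathcal C}$ is $\hat\psi=\psi\mathbf 1_{\mathcal C}-(\sigma m/n)w_{\mathcal C}$. Put $Q_R=\langle\hat\psi,R\hat\psi\rangle$. The spectral gap bound gives $\langle w_{\mathcal C},gw_{\mathcal C}\rangle\le Cn^{2\beta}\kappa(\mathcal C)$, and the first inequality follows.

Let $f:V\to\mathbb R$ and let $\mathcal C$ be the cluster of $o$. Let $\mathcal V_{\mathcal C}$ be the variance of $\langle f,\psi\rangle$ under $\mathbb P^0_{\mathcal C}$. Compute $\mathbb E^0[|\psi_o|\langle f,\psi\rangle^2]$ in two ways, conditioning on $\psi\mathbf 1_{\mathcal C}$ or on $\psi_o$. This gives
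$$\mathbb E^0\big[|\psi_o|\langle f,\hat\psi\rangle^2\big]=\mathbb E^0\Big[|\psi_o|\Big(\langle f,gf\rangle-\mathcal V_{\mathcal C}+\frac{(gf)(o)^2}{g(o,o)}\Big)\Big].$$

The difference $\langle f,gf\rangle-\mathcal V_{\mathcal C}$ is the squared distance from $gf$ to $\mathcal H_{\mathcal C}$. It is thus at most $\mathcal E(u)$ for any $u$ with $\bar u=0$ and $u=gf$ on $\mathcal C$.

If $|\mathcal C^+|\le n/2$, take $u$ linear on edges, equal to $gf$ on $\mathcal C^+$, and equal at the other vertices to the constant that makes $\bar u=0$. Then
$$\mathcal E(u)\le2\Delta\sum_Vu^2\le4\Delta\sum_{\mathcal C^+}(gf)^2 .$$
Otherwise take $u=gf$, so that $\mathcal E(u)\le2\Delta\sum_V(gf)^2$.

Now write $R=\sum_if_if_i^{\mathsf T}$, note that $\sum_i(gf_i)(x)^2=(gRg)(x,x)$, and sum over $i$ and $o$. ∎

Define
$$\Upsilon(\mathcal C)=\frac mN\min\Big(1,\frac{m+|\mathcal C|}N\Big).$$

**Proposition 10.**

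1. *We have $\chi_n\le CN^2$ and $\mathbb E^0\sum_{\mathcal C}m^2\le CN^2$.*
2. *We have $\limsup_n\mathbb E^0\sum_{\mathcal C\notin\mathcal R_L}\Upsilon(\mathcal C)\le CL^{-1/4}$.*
3. *If $a_n=O(N^{-1/2})$ and $\varepsilon>0$, then $\lim_{L\to\infty}\limsup_n\mathbb P^{a_n}\big(\sum_{\mathcal C\notin\mathcal R_L}|\mathcal C|^2>\varepsilon N^2\big)=0$.*

*Proof.* Write $\kappa=\kappa(\mathcal C)$. By Lemma 6, $m^2/\kappa\le\langle\mu_{\mathcal C},g\mu_{\mathcal C}\rangle$. When $\kappa\le N$, the last term in the first inequality of Lemma 9 is $o(m^2/\kappa)$. Lemma 9 with $R=g$ therefore gives $\mathbb E^0\sum_{\kappa\le N}m^3/\kappa\le C\chi_n$. By Cauchy–Schwarz and (6), for $u\le1$,
$$\mathbb E^0\sum_{\kappa\le uN}m^2\le C\chi_n^{1/2}u^{1/4}N .\tag{8}$$
By (5), $\mathbb E^0\sum_{\kappa>N}m^2\le N^2$. By Lemma 5, $\chi_n\le C\,\mathbb E^0\sum m^2+Cn\log n$. Hence $\chi_n\le CN\chi_n^{1/2}+CN^2$, which proves point 1.

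For point 2, we may work on $\Omega_{1/4}$ and replace $\Upsilon$ by $C\frac mN\min(1,\frac mN)$, at a cost $O(N^{-2}n\log n)$. On this event, an irregular cluster falls in one of three cases:

- $\kappa<N/L$. The contribution is $O(L^{-1/4})$ by (8).
- $\kappa\ge N/L$ and $m<N/L$. The contribution is $O(L^{-1/2})$ by (6).
- $m\ge cLN$. The contribution is $O(L^{-1})$ by point 1.

For point 3, constants may depend on $\sup_n|a_n|\sqrt N$. By Lemma 5, it suffices to show that the expectation of $\sum_{\mathcal C\notin\mathcal R_L}\min(1,m^2/N^2)$ on $\Omega_{1/4}$ is small.

Call a cluster *tame* if $\kappa\le N$ and $\kappa m\le N^2$. On tame clusters, the density in Proposition 7 with $K=\emptyset$ is bounded, so point 2 applies.

If the cluster of $o$ is not tame, then $|B_t|$ either reaches $\sqrt N$ before $0$ or avoids $0$ until time $N$. As the drift is $O(N^{-1/2})$, this has conditional probability at most $C|B_{t_o}|/\sqrt N$. The total mass of such clusters therefore has expectation at most $Cn/\sqrt N=CN$.

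On $\Omega_{1/4}$, an irregular cluster that is not tame has $m<N/L$ or $m\ge cLN$. So it satisfies $\min(1,m^2/N^2)\le Cm/(LN)$, and these clusters contribute $O(1/L)$. ∎

## 4 On the volume and the capacity

The goal of this section is the following law of large numbers.

**Proposition 11.** *Every subsequence of our graphs has a further subsequence along which the following holds for some $\lambda\in(0,\infty)$. For all $k,L,\varepsilon$ and all $a_n=O(N^{-1/2})$,*
$$\nu_k^{a_n}\big(K\in\mathcal R_L^k,\ |\kappa(K)-\lambda m(K)|>\varepsilon N\big)\to0,\qquad \nu_1^{a_n}\big(\mathcal C\in\mathcal R_L,\ \big||\mathcal C|-\theta_nm(\mathcal C)\big|>\varepsilon N\big)\to0 .$$
*For tori, no extraction is needed.*

The idea is that a sum of odd local functions of the field is, to first order, a constant times $\sum_x\psi_x$. Reversing the sign of one cluster must preserve this relation, so the relation holds cluster by cluster. Section 4.2 shows that capacity can be approximated by such local sums.

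A sign reversal changes $a$, so we average over the level. Let $\mathbb Q_A$ be the average of $\mathbb P^a$ over $|a|\le AN^{-1/2}$, and let $\mathbf M=\int_{\mathbb R}\mathbb P^a\,da$. Integrate Proposition 7 over $a$, with $K=\emptyset$, and complete the square. For $\Phi\geq0$ we get
$$\mathbf M\sum_{\mathcal C\in\mathcal R_L}\Phi(\psi\mathbf 1_{\mathcal C},\psi\mathbf 1_{\mathcal C^c})=\int_{\mathcal R_L}\nu_1^0(d\mathcal C)\sqrt{\frac{2\pi}{\kappa(\mathcal C)}}\,e^{\kappa(\mathcal C)m^2/(2n^2)}\int\Phi(\psi\mathbf 1_{\mathcal C},\varphi)\,\mathbb P_{\mathcal C}(d\varphi).\tag{9}$$
Since $\nu_1^0$ is symmetric, this measure is invariant under reversing the sign of $\mathcal C$. By Lemma 8, its total mass is at most $C_LN^{-1/2}$.

### 4.1 Local weights

Let $\mathsf B(x,r)$ be the union of the edges whose two endpoints are within distance $r$ of $x$.

**Lemma 12.** *Fix $r\geq1$. For each $x\in V$, let $F_x$ be an odd function of $\psi|_{\mathsf B(x,r)}$ with $|F_x|\le1$. Suppose that*
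$$\sum_xF_x=\sum_{\mathcal C}\sigma(\mathcal C)D(\mathcal C),$$
*where the weights $D(\mathcal C)$ depend only on $|\psi|$. Let $c_n=\frac1n\sum_x\frac d{da}\mathbb E^aF_x\big|_{a=0}$. Then $|c_n|\le C_r$, and for every $L$,*
$$N^{-1}\max_{\mathcal C\in\mathcal R_L}|D(\mathcal C)-c_nm(\mathcal C)|\to0\quad\text{in }\mathbb Q_1\text{-probability.}$$

*Proof.* By Lemma 4, point 4, the vertex values in $\mathsf B(x,r)$ form a uniformly nondegenerate Gaussian vector of bounded dimension. Since $\mathbb E^0F_x=0$, expanding its density in $a$ gives $|c_n|\le C_r$ and $|\mathbb E^a\sum_xF_x-c_nna|\le C_rna^2$ for $|a|\le1$.

If $\mathsf B(x,r)$ and $\mathsf B(y,r)$ are disjoint, the bridges on them are independent given the vertex values. For two jointly Gaussian vectors, the maximal correlation between square-integrable functions equals the maximal correlation between linear functions (Kolmogorov and Rozanov, 1960). Hence
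$$|\mathrm{Cov}(F_x,F_y)|\le4\Delta\sum_{x',y'}|g(x',y')|,$$
where $x'$ and $y'$ run over the vertices of the two balls. By Lemma 4, $\mathrm{Var}(\sum_xF_x)\le C_rn^{1+\beta}=o(N^2)$.

It follows that
$$Z=\sum_xF_x-c_nn\bar\psi=\sum_{\mathcal C}\sigma(\mathcal C)\big(D(\mathcal C)-c_nm(\mathcal C)\big)$$
satisfies $Z/N\to0$ in $\mathbb Q_A$-probability, for every $A$.

Call $\mathcal C\in\mathcal R_L$ *bad* if $|D(\mathcal C)-c_nm(\mathcal C)|>\varepsilon N$. Reversing the sign of a bad cluster changes $Z$ by more than $2\varepsilon N$, so $|Z|>\varepsilon N$ either before or after. It changes $\bar\psi$ by at most $2LN^{-1/2}$. With $A=1+2L$, the invariance of (9) gives
$$\mathbb Q_1[\text{number of bad clusters}]\le2A\,\mathbb Q_A\big[\#\mathcal R_L\,\mathbf 1_{|Z|>\varepsilon N}\big].$$
This tends to $0$ by Cauchy–Schwarz and Lemma 8. ∎

### 4.2 Localizing the capacity

Fix $s\in(0,1]$. Consider Brownian motion on $\tilde G$, killed at the vertices in such a way that its trace on $V$ has generator $-\mathcal L-s$. Let $G_s$ be its Green function and $h^K(x)$ its probability of hitting $K$ from $x$. Put
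$$\mathrm{cap}_s(K)=s\sum_{x\in V}h^K(x)=\mathcal E(h^K)+s\sum_{x\in V}h^K(x)^2 .$$

**Lemma 13.** *Let $K$ be a union of $k$ clusters of $\mathcal R_L$, let $\mu_K=|\psi|\mathbf 1_{K\cap V}$, and let $\delta>0$. As $n\to\infty$ with $k,L,s,\delta$ fixed, uniformly in $K$,*
$$|\kappa(K)-\mathrm{cap}_s(K)|\le C\,\#\{x\in K\cap V:|\psi_x|<\delta\}+C\delta^{-2}\langle\mu_K,R_s\mu_K\rangle+o(N).$$

*Proof.* Write $h=h^K=G_se$, where $e$ is the equilibrium measure of $K$, of total mass $\mathrm{cap}_s(K)$. It has an atom $s$ at each vertex of $K$. On each edge from a vertex $z\in K$ to a vertex $y\notin K$, it has an atom at the boundary point of $K$, equal to $|h'|$ on the rest of the edge. It has no other mass.

The outgoing derivatives of $h$ at $y$ sum to $sh(y)$, and each is at least $-1$. So every atom is at most $\Delta+1$. In particular $\mathrm{cap}_s(K)\le C|K|$ and $\bar h\to0$. The test function $(1-h)/(1-\bar h)$ then gives $\kappa(K)\le\mathrm{cap}_s(K)+o(N)$.

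Assign each atom to the corresponding vertex $z\in K$. Delete those with $|\psi_z|<\delta$, and call the remaining measure $e'$. Let $e''$ be its projection on $V$, obtained by splitting each atom linearly between the endpoints of its edge.

The kernel $g-G_s$ is the bilinear interpolation of $R_s-\frac1{sn}$, and $G_se'\le1$. Hence Lemma 6 gives
$$\kappa(K)\ge2e'(K)-\langle e',ge'\rangle\ge e'(K)-\langle e'',R_se''\rangle .$$

Let $\mathcal M=(\Delta+1)I-\mathcal L$. We have $e''\le C\delta^{-1}\mathcal M\mu_K$ entrywise. The matrix $\mathcal M$ commutes with $R_s$ and has norm $\Delta+1$, and the kernel $R_s+Cn^{\beta-1}$ has nonnegative entries. Therefore
$$\langle e'',R_se''\rangle\le C\delta^{-2}\big(\langle\mu_K,R_s\mu_K\rangle+n^{\beta-1}m(K)^2\big).$$
The last term is $o(N)$ since $\beta<1/3$. ∎

Whether two nearby points lie in the same cluster is not a local event. We get around this by using all clusters that are not small. Fix integers $r$ and $J$, and let $\mathcal O$ be the union of the clusters with at least $J$ vertices. Let $q_x(\mathcal C)$ be the probability that the killed Brownian motion from $x$ hits $\mathcal O$ before reaching distance $r$ from $x$, and first does so in $\mathcal C$. Set
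$$D(\mathcal C)=s\sum_{x\in V}q_x(\mathcal C),\qquad F_x=s\sum_{\mathcal C}\sigma(\mathcal C)q_x(\mathcal C).\tag{10}$$
These satisfy the hypotheses of Lemma 12 with radius $r+J$. For a union $K$ of distinct clusters $\mathcal C_1,\dots,\mathcal C_k$,
$$\sum_iD(\mathcal C_i)\le\mathrm{cap}_s(K)\le\sum_i\mathrm{cap}_s(\mathcal C_i).\tag{11}$$

**Lemma 14.** *For $n$ large,*
$$\mathbb Q_1\sum_{\mathcal C\in\mathcal R_L}\big(\mathrm{cap}_s(\mathcal C)-D(\mathcal C)\big)\le C_LN\Big[\Big(\frac\Delta{\Delta+s}\Big)^r+C_rJ^{-1/3}\Big].$$

*Proof.* For $n$ large, regular clusters have at least $J$ vertices. A path counted in $\mathrm{cap}_s(\mathcal C)$ but not in $D(\mathcal C)$ is of one of two kinds.

*Its trace on $V$ is in $\mathcal C^+$ after at least $r$ jumps.* Each visit to a vertex lasts on average at least $1/(\Delta+s)$. By reversibility, these paths contribute at most
$$s(\Delta+s)\sum_{z\in\mathcal C^+}\int_0^\infty e^{-st}P_z(\text{at least }r\text{ jumps by time }t)\,dt\le C|\mathcal C|\Big(\frac\Delta{\Delta+s}\Big)^r,$$
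where $P_z$ is the law of the unkilled walk.

*It starts from a vertex $x$ such that $\mathsf B(x,r)$ meets both $\mathcal C$ and $\mathcal O\setminus\mathcal C$.* The number of such $x$ is at most $C_r$ times the number of vertices of $\mathcal O\setminus\mathcal C$ within distance $2r$ of $\mathcal C$. We use (9) and the bound $\mathbb Q_1\le\sqrt N\,\mathbf M$. It then suffices to show that, for a vertex $y\notin\mathcal C$ with cluster $\mathcal C_y$,
$$\mathbb P_{\mathcal C}(|\mathcal C_y|\ge J)\le CJ^{-1/3}.\tag{12}$$

We need two known facts.

- The clusters under $\mathbb P_K$ are distributed as those of the Brownian loop soup of intensity $1/2$ on $\tilde G\setminus K$ (Lupu, 2016). They are therefore stochastically decreasing in $K$, and in (12) we may replace $\mathbb P_{\mathcal C}$ by $\mathbb P_U$, where $U=\mathcal C\cap V$.
- Under $\mathbb P_U$, the variable $Y=\min\{\mathcal E(f):f|_{\mathcal C_y}=1,\ f|_U=0\}$ satisfies $\mathbb P_U(Y>t)=\frac2\pi\arcsin\big((t\gamma)^{-1/2}\big)$ for $t\ge1/\gamma$, where $\gamma=\mathbb E_U\psi_y^2$ (Drewitz, Prévost and Rodriguez, 2022).

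Here $\gamma\ge1/\Delta$. Lemmas 4 and 6, applied with a uniform measure, show that any set containing $J$ vertices has $\kappa\ge cJ^{1-\beta}$. The minimizer $f$ for $Y$ satisfies $\bar f\ge\frac12$ or $1-\bar f\ge\frac12$. So on $\{|\mathcal C_y|\ge J\}$,
$$Y\ge\tfrac14\min\big(\kappa(U),\kappa(\mathcal C_y)\big)\ge cJ^{2/3}.$$
This proves (12). ∎

### 4.3 Proof of Proposition 11

By Lemma 8 and Cauchy–Schwarz, it is enough to show that, with $\mathbb Q_1$-probability tending to $1$, no regular cluster or tuple violates the stated bounds. For the volume, apply Lemma 12 to $F_x=\operatorname{sgn}\psi_x$. Then $D(\mathcal C)=|\mathcal C|$ and $c_n=\theta_n$.

For the capacity, Lemmas 4, 8 and 9 and Proposition 10 give
$$\mathbb Q_1\sum_{\mathcal C\in\mathcal R_L}\langle\mu_{\mathcal C},R_s\mu_{\mathcal C}\rangle\le C_Ls^\eta N+o(N).$$
Also $\langle\mu_K,R_s\mu_K\rangle\le k\sum_i\langle\mu_{\mathcal C_i},R_s\mu_{\mathcal C_i}\rangle$.

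For an integer $j\ge4$, choose the parameters in the following order:

1. $\delta$ from Lemma 5, for the event $\Omega_{1/j}$;
2. $s$ such that $\delta^{-2}s^\eta\le1/j$;
3. $r$, and then $J$, such that the bracket in Lemma 14 is at most $1/j$.

Let $c_n^{(j)}$ be the coefficient that Lemma 12 associates with (10). Combining Lemmas 12, 13 and 14, inequality (11) and Markov's inequality, we get for all $k,L,\varepsilon$
$$\limsup_n\ \mathbb Q_1\big(\exists K\in\mathcal R_L^k:\ |\kappa(K)-c_n^{(j)}m(K)|>\varepsilon N\big)\le\frac{C_{k,L}}{\varepsilon j}.\tag{13}$$

Extract a subsequence along which $c_n^{(j)}\to c^{(j)}$ for every $j$. Let $\lambda\in[-\infty,\infty]$ be a limit point of $(c^{(j)})$. If $\lambda\in(0,\infty)$, then (13) is the claim.

Otherwise, recall that $\kappa/m\in[L^{-2},CL^2]$ on $\mathcal R_L$. Then (13) shows that, for every $L$, the set $\mathcal R_L$ is empty with probability tending to $1$, and the claim holds with $\lambda=1$. (The conclusion of Section 5 shows that this case does not occur.)

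On tori, $g(x,y)$ converges to the Green function of $\mathbb Z^d$ for fixed $x,y$, by dominated convergence. For fixed $j$ and large $M$, $F_x$ is a fixed bounded function of the field on a fixed ball. So $c_n^{(j)}$ converges without extraction. ∎

## 5 Proof of the theorems

By Proposition 7, the exploration of a cluster ends when $|B_t|=(\kappa(K)+t)m/n$. By Proposition 11, $m$ is then close to $t/\lambda$, so the exploration ends near a parabola. We first show that it ends near the *first* hitting time of this parabola. We then compute the law of that time.

### 5.1 Optional stopping and the Feynman–Kac representation

Let $W$ be a Brownian motion started at $y>0$, with respect to a filtration $(\mathcal F_t)$. For $S\in[0,S_0]$, set
$$\wp(t)=t(S+t)/2,\qquad\tau^*=\inf\{t:W_t=\wp(t)\}.$$
Let $f$ be Lipschitz with compact support in $(0,\infty)$. In this subsection, constants depend on $f$ and $S_0$.

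**Lemma 15.** *Let $\tau$ be a stopping time not exceeding the first zero of $W$. Define $\xi$ by $W_\tau=(S+\tau)\xi/2$. Then*
$$|\mathbb Ef(\xi)-\mathbb Ef(\tau^*)|\le C\,\mathbb E\min(1,|\xi-\tau|).$$

*Proof.* Let $A$ be the maximum of the support of $f$, and put $\wp_A(t)=\wp(t\wedge A)$. We have
$$|f(\xi)-f(\tau)|\le C\min(1,|\xi-\tau|),\qquad|f(\tau)-f(\tau^*)|\le C|\wp_A(\tau)-\wp_A(\tau^*)| .$$
The last difference vanishes outside the two events below. We use that $W$, stopped at $0$, is a nonnegative supermartingale.

On $\{\tau<\tau^*\wedge A\}$, we have $\mathbb E[\wp(\tau^*)\mid\mathcal F_\tau]=\mathbb E[W_{\tau^*}\mid\mathcal F_\tau]\le W_\tau$. Hence
$$\mathbb E[\wp_A(\tau^*)-\wp_A(\tau)\mid\mathcal F_\tau]\le\min\big(\wp(A),W_\tau-\wp(\tau)\big)\le C\min(1,|\xi-\tau|).$$

The event $E=\{\tau^*<\tau\wedge A\}$ belongs to $\mathcal F_{\tau^*}$, so $\mathbb E[\wp_A(\tau^*)\mathbf 1_E]=\mathbb E[W_{\tau^*}\mathbf 1_E]\ge\mathbb E[W_\tau\mathbf 1_E]$. Hence
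$$\mathbb E[(\wp_A(\tau)-\wp_A(\tau^*))\mathbf 1_E]\le\mathbb E(\wp_A(\tau)-W_\tau)^+\le C\,\mathbb E\min(1,|\xi-\tau|).\qquad∎$$

**Lemma 16.** *We have*
$$\Big|\frac1y\mathbb Ef(\tau^*)-\int_0^\infty f(t)\,t\,\varpi(t)\,e^{-\frac12\int_0^t\wp'(u)^2du}\,dt\Big|\le Cy .$$

*Proof.* We may assume $y\le1$. Let $\zeta$ be the first zero of $W$. Girsanov's theorem and an integration by parts, using $\wp'(0)=S/2$ and $\wp''=1$, give
$$\mathbb Ef(\tau^*)=\mathbb E\Big[f(\zeta)\exp\Big(\frac{Sy}2+\int_0^\zeta W_u\,du-\frac12\int_0^\zeta\wp'(u)^2du\Big)\Big].$$
The time $\zeta$ has density $y(2\pi t^3)^{-1/2}e^{-y^2/(2t)}$. Given $\zeta=t$, the path is distributed as the norm of a three-dimensional Brownian bridge from $(y,0,0)$ to $0$. It can therefore be coupled to stay within distance $y$ of a Brownian excursion of length $t$. The claim follows by Brownian scaling. ∎

### 5.2 Convergence of the Palm measures

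We work along a subsequence given by Proposition 11, and constants may now depend on $\lambda$. Put
$$\omega=\Big(\frac2{\lambda n}\Big)^{1/3},\qquad v=\frac{n\omega}2,\qquad T=\lambda v=\omega^{-2}.$$
Assume that $a_n/\omega\to\alpha$, and write $\nu_k=\nu_k^{a_n}$ and $x(\mathcal C)=\sigma m/v$.

Fix $\varepsilon\in(0,1)$ and let $I=\{x:\varepsilon<|x|<1/\varepsilon\}$. Take $L$ large enough that, for some $\varepsilon'>0$, every cluster with $x(\mathcal C)\in I$, $|\kappa(\mathcal C)-\lambda m|\le\varepsilon'N$ and $\big||\mathcal C|-\theta_nm\big|\le\varepsilon'N$ is $L$-regular. For $x_1,\dots,x_k\in I$, write $P=\sum_i\max(x_i,0)$ and $Q=\sum_i\max(-x_i,0)$.

**Proposition 17.** *For every $k$, the image of $\nu_k$ restricted to $\mathcal R_L^k$ under $(x(\mathcal C_1),\dots,x(\mathcal C_k))$ converges vaguely on $I^k$ to the measure with density*
$$e^{-\Gamma_\alpha(P)-\Gamma_{-\alpha}(Q)}\prod_{i=1}^k\varpi(|x_i|).\tag{14}$$

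*Proof.* The case $k=0$ is trivial. Assume the claim for $k$. Let $\tilde\nu$ be the measure on pairs $(K,\mathcal C)$ given by
$$\tilde\nu(\Phi)=\int_{\mathcal R_L^k}\nu_k(dK)\ \mathbb E^0_K\sum_{\mathcal C}\Phi(K,\mathcal C).$$
This is (7) without the exponential weight.

**The remainder.** We claim that
$$\tilde\nu\Big(\frac mv\min\Big(1,\Big|\frac mv-\frac\tau T\Big|\Big)\Big)\to0\qquad\text{and}\qquad\tilde\nu\big(x(\mathcal C)\in I,\ \mathcal C\notin\mathcal R_L\big)\to0 .\tag{15}$$
Take $L''\ge L'\ge L$ and split the pairs into three groups.

*First, $m>L'N$ or $\tau>L'N$.* Both integrands are $O(m/v)$. We have $\mathbb E_K^0\sum m^2\le C_LN^2$, by (5) if $k\ge1$ and by Proposition 10 if $k=0$. Together with (6), this shows that the group contributes $O(L'^{-1/2})$.

In the other two groups, $m\le L'N$ and $\tau\le L'N$. There $\tilde\nu$ is at most a constant, independent of $L''$, times $\nu_{k+1}$.

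*Second, $\mathcal C\notin\mathcal R_{L''}$.* By Lemma 6, $\tau\le C|\mathcal C|$ when $|\mathcal C|\le N$, so both integrands are $O(\Upsilon(\mathcal C))$. Also $\kappa(\mathcal C)\le\kappa(K)+\tau=O(N)$. By Lemma 8, point 2, and Proposition 10, the upper limit of the contribution is $O(L''^{-1/4})$ for fixed $L'$.

*Third, $\mathcal C\in\mathcal R_{L''}$.* This group has bounded measure, and the integrands are bounded on it. By Proposition 11 for $k$ and $k+1$, we have $\tau/T-m/v\to0$ in measure. By Proposition 11 for one cluster, Lemma 8 and the choice of $L$, the set $\{x(\mathcal C)\in I,\ \mathcal C\notin\mathcal R_L\}$ has vanishing measure.

Letting $n$, then $L''$, then $L'$ tend to infinity proves (15).

**The limit of $\tilde\nu$.** Under $\hat{\mathbb P}_K$, put $W_t=\sigma B_{t_o+Tt}/\sqrt T$, $y=W_0$ and $S=(\kappa(K)+t_o)/T$. By (3) and the identity $n/v=2\sqrt T$, Lemma 15 applies to the stopping time $(\tau-t_o)/T$, with $\xi=m/v$. By (4) and the symmetry of $\mathbb P^0_K$, for either sign,
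$$\mathbb E_K^0\sum_{\mathcal C:\,\sigma=\pm1}\frac mv\,f\Big(\frac mv\Big)=\hat{\mathbb E}_K\big[f(\xi)/y\big].$$

Apply Lemmas 15 and 16 conditionally on $(o,\psi_o)$, and integrate over $K$. By (4), the error from Lemma 15 is at most a constant times the first quantity in (15), plus a term $O(n/(vT))=o(1)$ due to $t_o$. The error from Lemma 16 vanishes because $\hat{\mathbb E}_K[y]\le C/\sqrt T$.

By Proposition 11, $S-(P+Q)\to0$ in measure, where $P$ and $Q$ refer to the $k$ clusters of $K$. Use the induction hypothesis and the second part of (15). The image of $\tilde\nu$, restricted to $\{\mathcal C\in\mathcal R_L\}$, converges vaguely on $I^{k+1}$ to the density (14) multiplied by
$$\varpi(|x|)\exp\Big(-\frac12\int_0^{|x|}\wp'(u)^2du\Big),\qquad\wp'(u)=\frac{P+Q}2+u,\tag{16}$$
where $x$ is the last coordinate.

**The change of measure.** On $\mathcal R_L^{k+1}$ the weight in (7) is bounded. We have $b\sqrt T=\hat b+o(1)$, with $\hat b=\alpha-(P-Q)/2$. By (3) and Proposition 11, the weight differs from
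$$\exp\big(\sigma\hat b\,\wp(|x|)-\hat b^2|x|/2\big)$$
by a quantity that tends to $0$ in measure. Multiplying (16) by this continuous function replaces $\wp'(u)$ by
$$\wp'(u)-\sigma\hat b=\begin{cases}P+u-\alpha&\text{if }x>0,\\ Q+u+\alpha&\text{if }x<0.\end{cases}$$
The exponential in (16) thus becomes $e^{\Gamma_\alpha(P)-\Gamma_\alpha(P+x)}$ in the first case and $e^{\Gamma_{-\alpha}(Q)-\Gamma_{-\alpha}(Q+|x|)}$ in the second. This gives (14) for $k+1$. ∎

### 5.3 Proof of Theorems 1 and 3 and of Corollary 2

By (1), the densities (14) are the factorial moment densities of the point process formed by $\mathcal X^\alpha$ and an independent copy of $-\mathcal X^{-\alpha}$. On $I^k$ they are bounded by $C_\varepsilon^k$, so the method of moments applies. Hence $\{x(\mathcal C):\mathcal C\in\mathcal R_L\}$ converges in distribution to this point process, for the vague topology on $I$. This holds for every $\varepsilon$ and every sufficiently large $L$.

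By Proposition 11, we may replace $m(\mathcal C)$ by $|\mathcal C|/\theta_n$ for regular clusters. By Proposition 10, point 3, the rescaled volumes of the irregular clusters are negligible in $\ell^2$ as $L\to\infty$. These include all clusters with volume outside $[cN/L,LN]$. The convergence of Theorem 1 follows along the subsequence, with $\lambda$ in place of $\lambda_n$.

All terms of the limit are positive. So, for fixed $i$, the cluster $\mathcal C_i^\pm$ is $L$-regular with probability close to $1$ when $L$ and then $n$ are large. Proposition 11 then gives Theorem 3, again with $\lambda$ in place of $\lambda_n$.

Taking $a_n=0$ shows that $\lambda_n\to\lambda$ along the subsequence, so both theorems hold there as stated. Every subsequence has such a further subsequence. Therefore $\lambda_n$ is bounded away from $0$ and $\infty$, and both theorems hold along the full sequence.

If the spectral gap is at least $\gamma>0$, then $p_t(x,x)-\frac1n\le e^{-\gamma t}$, so Assumptions 1 hold for every $d$. On $(\mathbb Z/M\mathbb Z)^d$ we have the standard bounds $p_t(x,x)\le Ct^{-d/2}$ for $t\le M^2$, and $p_t(x,x)-\frac1n\le CM^{-d}e^{-ct/M^2}$ for $t\ge M^2$. So Assumptions 1 hold when $d\ge7$. In that case $\lambda_n$ converges because no extraction is needed, and $\theta_n$ converges because $g(x,x)$ does. ∎

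## 6 Appendix

### 6.1 Proof of Lemma 4

Let $\gamma$ be the spectral gap. Summing the heat kernel bound over $x$ at $t=1/\gamma$ gives $e^{-1}\le C_0n\gamma^{d/2}$, that is, $\gamma\ge cn^{-\beta}$.

The kernel $p_t-\frac1n$ is positive semidefinite, so $|p_t(x,y)-\frac1n|\le C_0t^{-d/2}$. Its negative part is therefore at most $\min(\frac1n,C_0t^{-d/2})$, whose integral is at most $Cn^{\beta-1}$. This proves point 1. Since $\sum_yg(x,y)=0$, it also proves the first half of point 2. The second half follows from
$$\sum_{y\in U}g(x,y)\le\int_0^\infty\min\big(1,C_0|U|t^{-d/2}\big)\,dt .$$

For $u\in\{0,\eta\}$, the entry $g^{3+u}(x,x)$ is a constant times $\int_0^\infty t^{2+u}(p_t(x,x)-\frac1n)dt$, which is bounded. On an eigenvector of $\mathcal L$ with eigenvalue $z>0$, the matrix $gR_sg$ acts as multiplication by $z^{-3}s/(z+s)\le s^\eta z^{-3-\eta}$. This proves point 3.

Finally, $\mathcal L\le2\Delta I$. For $f$ supported on $U$, this gives
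$$\langle f,gf\rangle\ge\frac1{2\Delta}\Big(\|f\|^2-\frac1n\Big(\sum_xf(x)\Big)^2\Big)\ge\frac1{2\Delta}\Big(1-\frac{|U|}n\Big)\|f\|^2,$$
which proves point 4. ∎

### 6.2 Proof of Lemma 5

There are at most $n(e\Delta)^k$ connected sets of $k$ vertices. Each has at most $2^k$ subsets of size $j=\lceil\varepsilon k\rceil\le n/2$. By Lemma 4, point 4, the field on such a subset has a density bounded by $C^j$. So $|\psi|<\delta$ on the whole subset with probability at most $(2C\delta)^j$.

Choose $\delta$ so small that $2e\Delta(2C\delta)^\varepsilon\le e^{-12}$. Then
$$\mathbb P^a(\Omega_\varepsilon^c)\le n\sum_{k\ge\log n}e^{-12k}\le n^{-10}.\qquad∎$$
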